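# Small Coefficients in Cutting Planes: Hardness of Tseitin Formulae and a Strict Hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cutting planes is the standard proof system for linear reasoning over 0/1 variables. We study how the length of its proofs depends on the size of their coefficients. Tseitin formulae were long conjectured to be exponentially hard for the system, until Dadush and Tiwari found refutations of quasi-polynomial length. We prove that the conjecture does hold for small coefficients: on suitable bounded-degree graphs with $n$ vertices, refutations with coefficients at most $n^{1/100}$ have length at least $\exp(n^{1/100})$. We then show that the bounded-coefficient systems form a strict hierarchy. For every $k\ge1$, there are formulae that have polynomial refutations with coefficients at most $2k+2$, but need exponential length with coefficients at most $2k+1$. Both results rest on a geometric lemma that makes random projections applicable to dag-like cutting planes proofs.

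## 1 Introduction

Given an unsatisfiable formula in conjunctive normal form (CNF), a *cutting planes* refutation reads its clauses as linear inequalities and derives $0\ge1$ by linear combination and rounding [7]. The resulting system, CP, models reasoning used in integer programming and pseudo-Boolean solving.

The coefficients in a refutation can be exponentially large, and it is natural to restrict them. The system $\mathrm{CP}^*$ admits polynomially bounded coefficients. The system $\mathrm{CP}^k$ of Galesi, Pudlák and Thapen [13] admits coefficients of absolute value at most $k$. Already $\mathrm{CP}^2$ simulates resolution and has short proofs of the pigeonhole principle. The question whether larger coefficients shorten proofs goes back to Buss and Clote [6]. As far as we know, the literature contains no superpolynomial separation in length even between $\mathrm{CP}^2$ and CP.

This paper separates the systems $\mathrm{CP}^k$ from one another, and hence from $\mathrm{CP}^*$. The established lower bound methods, interpolation and lifting, are not suited to this task, because they apply equally to all of these systems. Random restrictions also appear useless, since a wide inequality need not become trivial when most of its variables are fixed. We overcome the second obstacle with a *localisation lemma*. At a well-chosen point of the cube, and up to a well-chosen line of the proof, every inequality either has large slack or is almost a multiple of one common vector. A substitution that cancels this vector simplifies all lines at once.

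Our first application concerns Tseitin formulae, which were conjectured to be exponentially hard for CP [7]. Dadush and Tiwari [8] disproved the conjecture by a construction that does not keep coefficients small. We show that the conjecture is true for coefficients up to a fixed power of the formula size.

Our second application concerns case distinctions. An inequality that holds in only one of many cases must be switched off in the others, and bounded coefficients limit which inequalities can be switched off. We turn this observation into an exponential separation between $\mathrm{CP}^{2k+1}$ and $\mathrm{CP}^{2k+2}$.

Both lower bounds are robust. They restrict only the inequalities obtained by rounding, so linear combinations may have any number of premises and coefficients of any size. They also tolerate semantic inferences.

## 2 Background

### 2.1 Cutting Planes with Bounded Coefficients

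*Lines.* A *line* is an inequality $a\cdot x\ge b$ with integer data. Its *weight* is $\max_i|a_i|$, its *width* is the number of non-zero $a_i$, and its *degree* is
$$b-\min\{a\cdot x \mid x \text{ in the unit cube}\}.$$
We identify $\neg x$ with $1-x$. A line of degree $D$ can then be written as $\sum_i|a_i|\,\xi_i\ge D$ with literals $\xi_i$. A clause stands for the line saying that the sum of its literals is at least $1$. For a CNF $F$, let $P(F)$ be the set of real points of the cube that satisfy all clauses of $F$.

*Refutations.* A CP refutation of $F$ derives $0\ge1$ from the clauses and the bounds $0\le x_i\le1$. Its rules are linear combination with positive integer multipliers, and *division*, which infers $a\cdot x\ge\lceil b/d\rceil$ from $da\cdot x\ge b$ for an integer $d\ge2$. The *length* is the number of lines. In $\mathrm{CP}^k$, every line has weight at most $k$.

*Probability.* We use Hoeffding's inequality: a sum of independent variables, with ranges of lengths $c_i$, exceeds its mean by $\theta$ or more with probability at most $\exp(-2\theta^2/\sum_i c_i^2)$. The same bound holds for the lower tail.

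### 2.2 A Calculus of Cuts

*Cut refutations.* We prove our lower bounds for a more liberal calculus. A *cut derivation* from $F$ is a sequence of lines in which every line $a\cdot x\ge b$ has one of two justifications:

- **CUT:** every point of $P(F)$ that satisfies all earlier lines has $a\cdot x>b-1$.
- **SEM:** the line holds at every 0/1 point that satisfies two given earlier lines.

Clauses and bounds are instances of CUT. A *cut refutation* ends in $0\ge1$. Its weight, width and degree are the maxima over its lines.

*Example 1.* From a CP refutation, keep only the conclusions of divisions and the last line. Every discarded line is a real consequence of $P(F)$ and the earlier retained lines. The result is therefore a cut refutation of no greater length. Applied to a $\mathrm{CP}^{2k+1}$ refutation, this gives a cut refutation of weight at most $k$. □

*Projections.* Suppose $\rho$ replaces each variable of $F$ by $0$, by $1$, or by a literal over the variables of another CNF $F'$. We call $\rho$ a *projection from $F$ to $F'$* if the affine map that it defines sends $P(F')$ into $P(F)$. We write $\ell|\rho$ for the substituted line.

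**Lemma 2 (Projection).** *Let $\ell_1,\dots,\ell_s$ be a cut derivation from $F$, and let $\rho$ be a projection to $F'$ such that $\ell_s|\rho$ is false on the whole cube. Then $\ell_1|\rho,\dots,\ell_{s-1}|\rho,\ 0\ge1$ is a cut refutation of $F'$. It remains one if lines that hold on the whole cube are replaced by $0\ge0$.*

*Proof.* The affine map sends $P(F')$ into $P(F)$ and 0/1 points to 0/1 points, so both justifications are preserved. A line $a\cdot x\ge b$ that is false on the cube has $a\cdot x\le b-1$ at every vertex, and thus everywhere. Its justification then says that no point satisfies the premises, which also justifies $0\ge1$. The last claim is immediate. □

## 3 Lower Bounds for Tseitin Formulae

### 3.1 Localising a Refutation

We aim to find a projection under which every line of a short refutation becomes narrow. Constants alone do not achieve this.

*Example 3.* Consider $x_1+\dots+x_M\ge M/2$. If most variables are fixed and the line remains undecided, it still depends on all the others. Under the substitution $x_1\mapsto z$, $x_2\mapsto1-z$, however, it does not depend on $z$. The same is true of every line whose coefficients at $x_1$ and $x_2$ agree. □

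Such cancellations can be arranged for one coefficient vector, whereas a refutation may contain exponentially many. The next lemma shows that one vector is enough.

**Lemma 4 (Localisation).** *Let $a_j\cdot x\ge b_j$, for $1\le j\le S$, be inequalities in at most $M$ variables, with integer coefficients in $[-k,k]$ and real $b_j$. Let $\Lambda>0$ and*
$$Q=34\,k^4\sqrt{M\Lambda}. \tag{1}$$
*There are an index $s$, a point $y$ of the cube, and an integer vector $a$ with entries in $[-k,k]$ such that*

1. *$s=S$ or $a_s\cdot y\le b_s-\Lambda$;*
2. *for every $j<s$ with $a_j\cdot y<b_j+\Lambda$, the vector $a_j$ agrees with a real multiple of $a$ outside a set $X_j$ of at most $Q$ coordinates.*

We call the lines in item 2 *live*, and the other lines before $s$ *dead*. The proof is in Appendix A. The idea is to place a ball at the centre of the cube and to stop at the first line that cuts deeply into it. Because the ball is curved, an earlier line can be nearly tight at the deepest point of this cut only if its coefficient vector is short or points in almost the same direction.

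### 3.2 Tseitin Formulae on Expanders

Let $G$ be a connected loop-free multigraph with charges $\chi(u)\in\{0,1\}$ of odd sum. The *Tseitin formula* $\mathrm{Ts}(G)$ has a variable for each edge. For each vertex $u$, it contains the clauses that exclude the assignments to the incident edges violating $\sum_{e\ni u}x_e\equiv\chi(u)\pmod2$.

Fix $d\ge3$ and $\lambda<1$. An *expander* is a $d$-regular multigraph whose normalised adjacency matrix has all eigenvalues but one in $[-\lambda,\lambda]$. A *sixfold expander* is an edge-disjoint union of six expanders on the same vertices. Repeating each edge of an explicit expander six times gives an example. A random 18-regular graph on an even number of vertices is also one, with probability tending to 1, for $d=3$ and $\lambda=0.99$ [12, 24].

**Theorem 5.** *Let $G$ be a sixfold expander on $n$ vertices, with $n$ sufficiently large. Every cut refutation of $\mathrm{Ts}(G)$ of weight at most $n^{1/100}$ has length at least $\exp(n^{1/100})$.*

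The proof has two parts. The first is a width bound of a familiar kind [5, 15, 21, 22], proved for our calculus in Appendix B.1. We write $\delta(W)$ for the set of edges leaving a vertex set $W$.

**Lemma 6.** *Let $H$ be a cubic graph on $T=288t$ vertices such that $|\delta(W)|\ge|W|/6$ whenever $|W|\le T/2$. Then $\mathrm{Ts}(H)$ has no cut refutation of width at most $4t$.*

The second part, in Appendix B.2, is a projection from $\mathrm{Ts}(G)$ to $\mathrm{Ts}(H)$. Each edge of $H$ is routed through $G$ along two random walks on which the vector $a$ of Lem. 4 has equal sums. One walk receives a variable $z$ and the other $1-z$, so that $a$ cancels. A live line then depends only on the few edges of $H$ whose walks meet its set $X_j$.

These formulae have size $O(n)$, and they have CP refutations of length $n^{O(\log n)}$ [8, 11]. Together with Example 1, this yields:

**Corollary 7.** *Tseitin formulae on sixfold expanders have quasi-polynomial CP refutations, but need length $\exp(n^{1/100})$ in $\mathrm{CP}^k$ for all $k\le n^{1/100}$.*

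## 4 The Coefficient Hierarchy

Throughout this section, $k,t\ge1$ are integers, and
$$m=48(k+1)t,\qquad n=2(k+1)m,\qquad w=\lceil\log_2 7n\rceil .$$

### 4.1 A Formula that Requires Large Degree

We start from a variant $\Psi$ of the coloured local search principle [17, 23]. Its *nodes* are the pairs $(i,v)$ with a layer $0\le i\le3n$ and $v\in\{0,1\}^w$. The *source* is $o=(0,0^w)$, and the nodes of layer $3n$ are *sinks*. Each node $u$ has variables $g_{u,c}$ for $c\in[n]$, meaning that $u$ has colour $c$, and pointer variables $p_{u,0},\dots,p_{u,w}$.

An assignment $\alpha$ to the pointer variables has the *value* $\hat\alpha=(\alpha_1\oplus\alpha_0,\dots,\alpha_w\oplus\alpha_0)$. Complementing all bits of $\alpha$ preserves this value. Let $[p_u\ne\alpha]$ be the clause that excludes $\alpha$, and fix a surjection $\gamma\colon\{0,1\}^w\to[n]$. For all $c$ and $\alpha$, the clauses of $\Psi$ are
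$$
\begin{aligned}
&\neg g_{o,c},\\
&[p_u\ne\alpha]\vee\neg g_{(i+1,\hat\alpha),c}\vee g_{u,c} &&\text{for $u$ in layer } i<3n,\\
&[p_u\ne\alpha]\vee g_{u,\gamma(\hat\alpha)} &&\text{for sinks } u .
\end{aligned}
$$
Thus the source has no colour, every node inherits the colours of its successor, and every sink has a colour.

**Lemma 8.** *Every cut refutation of $\Psi$ has width at least $n$.*

We obtain a formula $F$ by replacing each variable of $\Psi$ with the majority of a *triple* of new variables. More precisely, for each clause $C$ of $\Psi$, and each assignment to the triples of $C$ whose majorities falsify $C$, the formula $F$ contains the clause that excludes this assignment. It also contains $x_1\vee x_2\vee x_3$ for every triple. Let $N$ be the number of variables of $F$.

**Lemma 9.** *Every cut refutation of $F$ of degree at most $n-m$ has length at least $e^t$.*

The two lemmas are proved in Appendices C.1 and C.2.

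### 4.2 Case Distinctions with Bounded Coefficients

Let $F^1,\dots,F^r$ be copies of $F$ on disjoint variables, where $r=10^{12}k^{18}N^3t$. We add *selectors* $\sigma_l$ and $s_{l,h}$ for $l\in[r]$ and $h\in[m]$. Copy $l$ has $2m$ *tags*, namely the clauses
$$\neg s_{l,h}\qquad\text{and}\qquad\textstyle\bigvee_{l'\ne l}s_{l',h}\qquad(h\in[m]).$$
Assign a tag $\tau_{l,c}$ to each colour $c$, using every tag exactly $k+1$ times. The formula $\Phi_{k,t}$ consists of the clauses
$$
\begin{aligned}
&\sigma_1\vee\dots\vee\sigma_r,\\
&\neg\sigma_l\vee s_{l,h},\qquad \neg\sigma_l\vee\neg s_{l',h} &&\text{for } l'\ne l,\\
&\neg\sigma_l\vee C &&\text{for } C\in F^l,\\
&x_1\vee x_2\vee x_3\vee\tau_{l,c} &&\text{for the triple of each $g_{u,c}$ in } F^l .
\end{aligned}
$$
We call the last kind *tag clauses*. *Mode $l$* sets $\sigma_l,s_{l,1},\dots,s_{l,m}$ to $1$ and all other selectors to $0$. It falsifies the tags of copy $l$ and satisfies those of every other copy. It therefore reduces $\Phi_{k,t}$ to $F^l$ and leaves the other copies unconstrained.

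**Theorem 10.** *The formula $\Phi_{k,t}$ has size polynomial in $k$ and $t$. Moreover:*

1. *It has a $\mathrm{CP}^{2k+2}$ refutation of length polynomial in $k$ and $t$, which only adds two lines at a time and divides by $2$.*
2. *Each of its cut refutations of weight at most $k$ has length at least $e^t$.*

The proof is in Appendices C.3 and C.4. Intuitively, refuting one copy needs lines of degree about $n=2(k+1)m$. In any other mode, the selectors alone have to make these lines true. Two modes differ in only $2m+2$ selectors, which is enough at weight $k+1$ but not at weight $k$. Localisation shows that a refutation cannot escape this limit by mixing all the copies in its lines. By Example 1, we obtain:

**Corollary 11.** *For every constant $k\ge1$, the system $\mathrm{CP}^{2k+2}$ is exponentially stronger than $\mathrm{CP}^{2k+1}$, and cut refutations of weight $k+1$ are exponentially stronger than those of weight $k$. In particular, no $\mathrm{CP}^k$ with constant $k$ polynomially simulates $\mathrm{CP}^*$.*

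## 5 Related Work and Conclusion

**Related work.** Galesi et al. [13] study $\mathrm{CP}^k$ and prove a super-constant lower bound on its space. De Rezende et al. [9] separate CP from $\mathrm{CP}^*$ when length and space are bounded simultaneously. These are the closest earlier results on the role of coefficients. Neither gives a separation in length alone.

Bonet et al. [4] and Pudlák [20] prove exponential lower bounds for $\mathrm{CP}^*$ and CP by interpolation, and Garg et al. [14] do so by lifting. These methods do not give exponential bounds for Tseitin formulae, whose associated communication problem is easy [2, 11]. Linear lower bounds are known for their rank and depth [5, 11].

Beame et al. [2] give quasi-polynomial branching proofs of Tseitin formulae with small coefficients. Dadush and Tiwari [8] translate these into CP, and Fleming et al. [11] generalise the translation. Theorem 5 shows that no efficient translation can keep coefficients below $n^{1/100}$.

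Filmus et al. [10] show that the rule SEM strengthens CP exponentially. Lauria and Thapen [18] prove that $\mathrm{CP}^*$ simulates semantic proofs with constant coefficients. By Theorem 10, the converse simulation fails.

Several of our ingredients have precedents. Projections that route a small Tseitin formula along paths of a large graph are used for bounded-depth Frege systems by Pitassi et al. [19] and Håstad [16]. We balance the paths by dependent random choice, as used for subdivisions by Alon et al. [1]. The strategy behind Lem. 8 adapts Thapen's resolution width bound [23] to fractional points, in the manner of the protection arguments of [5].

**Conclusion.** We have shown that Tseitin formulae are exponentially hard for cutting planes with small coefficients, and that every increase in the permitted weight of cuts can shorten proofs exponentially. The exponent $1/100$ has not been optimised, but Lem. 4 gives no information once $k$ exceeds a fixed power of the number of variables. Our results therefore do not separate $\mathrm{CP}^*$ from CP, and they leave open whether Tseitin formulae are hard for coefficients of arbitrary polynomial size.

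## A Lemma 4: Live Lines are Almost Parallel

Let $\bar y$ be the centre of the cube, let $\|\cdot\|$ be the Euclidean norm, and put
$$R=\sqrt{\Lambda/(2k)},\qquad v_j=b_j-a_j\cdot\bar y .$$
Let $s$ be the first index with $v_s+R\|a_s\|\ge2\Lambda$, or $s=S$ if there is none. We first choose $y$ and $a$ so that item 1 holds and every live line satisfies
$$\min_{\nu\in\mathbb R}\|a_j-\nu a\|^2\le 6\Lambda\|a_j\|/R. \tag{2}$$
We distinguish two cases.

- *$s=S$ or $v_s\ge\Lambda$.* Take $y=\bar y$ and $a=0$. A live line has $-\Lambda<v_j<2\Lambda-R\|a_j\|$. Hence $\|a_j\|<3\Lambda/R$, which gives (2).

- *Otherwise.* Take $a=a_s$. Then $\|a\|>\Lambda/R=2kR$, so $y=\bar y-Ra/\|a\|$ lies in the cube. Furthermore $b_s-a\cdot y=v_s+R\|a\|\ge2\Lambda$. Consider a live line with $a_j\ne0$, and let $\theta$ be the angle between $a_j$ and $a$. Then
$$-\Lambda<b_j-a_j\cdot y=v_j+R\|a_j\|\cos\theta<2\Lambda-R\|a_j\|(1-\cos\theta).$$
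The left side of (2) is $\|a_j\|^2\sin^2\theta\le2\|a_j\|^2(1-\cos\theta)$, and (2) follows.

Now fix a live line and a minimiser $\nu$ in (2). Put $\varepsilon=a_j-\nu a$, and let $X_j$ consist of the coordinates $i$ with $|\varepsilon_i|\ge1/(2k)$. Since $\|a_j\|\le k\sqrt M$,
$$|X_j|\le4k^2\cdot6\Lambda k\sqrt M/R=24\sqrt2\,k^{7/2}\sqrt{M\Lambda}\le Q .$$
For $i,i'\notin X_j$, the integer
$$a_{j,i}\,a_{i'}-a_{j,i'}\,a_i=\varepsilon_ia_{i'}-\varepsilon_{i'}a_i$$
has absolute value below $1$ and is thus zero. Here $a_i$ and $a_{i'}$ denote entries of $a$. If $a$ has a non-zero entry outside $X_j$, it follows that $a_j$ is a multiple of $a$ outside $X_j$. If not, then $|a_{j,i}|<1$ for all $i\notin X_j$, and $a_j$ vanishes there. □

## B Proofs for Tseitin Formulae

### B.1 Proof of Lemma 6: Narrow Refutations do not Exist

Let $D$ be a set of at most $12t$ edges. Consider the vertex sets $W$ with $|W|\le T/2$ and $\delta(W)\subseteq D$. By expansion, each has at most $72t=T/4$ vertices, so these sets are closed under symmetric difference. The equations
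$$\textstyle\sum_{e\in\delta(W)}z_e\equiv\sum_{v\in W}\chi(v)\pmod 2$$
therefore form a linear space. It does not contain $0\equiv1$, because $\delta(W)=\emptyset$ forces $W=\emptyset$. Let $\mathrm{Sol}(D)\subseteq\{0,1\}^D$ be its non-empty set of solutions.

For $D\subseteq D'$, the equations for $D'$ that mention only $D$ are exactly the equations for $D$. Restriction is hence an affine surjection from $\mathrm{Sol}(D')$ onto $\mathrm{Sol}(D)$, and its fibres have equal size.

Take a cut derivation of width at most $4t$. We show by induction that a line $\ell$ with variable set $D$ holds under every $\alpha\in\mathrm{Sol}(D)$. This excludes the line $0\ge1$.

- *SEM.* Extend $\alpha$ to a solution on the variables of $\ell$ and of both premises. The extension satisfies the premises, and hence $\ell$.

- *CUT.* For each edge $e$, let $q_e$ be the mean of $z_e$ over the extensions of $\alpha$ in $\mathrm{Sol}(D\cup\{e\})$. If $|D'|\le4t$, then on $D'$ the point $q$ is the mean of the extensions of $\alpha$ in $\mathrm{Sol}(D\cup D')$. It is thus an average of elements of $\mathrm{Sol}(D')$. It follows that $q$ satisfies all clauses and all earlier lines. Writing $\ell$ as $a\cdot z\ge b$, we get $a\cdot\alpha=a\cdot q>b-1$, and so $a\cdot\alpha\ge b$. □

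### B.2 Proof of Theorem 5: A Balanced Projection

Let $G$ be the union of the expanders $G_1,\dots,G_6$, and let $M=3dn$ be its number of edges. Put $k=\lfloor n^{1/100}\rfloor$, $t=\lceil n^{1/100}\rceil$ and $T=288t$. Suppose that $\mathrm{Ts}(G)$ has a cut refutation of weight at most $k$ and length $S\le e^t$.

A simple graph $H$ as in Lem. 6 exists for large $T$: almost all cubic graphs satisfy $|\delta(W)|\ge2|W|/11$ for $|W|\le T/2$ [3]. By Vizing's theorem, its edges $g$ can be given classes $c(g)\in[4]$ so that each class is a matching.

*Step 1: Localisation.* Choose $h=O(\log n)$ with $\lambda^h\le1/(2n)$. In each $G_c$, any two vertices are then joined by at least $d^h/(2n)$ walks of length $h$. Put
$$\Lambda=3k\sqrt{Mt}+3kTh(h+1)+1,\qquad q=(2kh+1)^4,\qquad f=24q^2T^2 .$$
Set the variables of $G_5$ and $G_6$ to $1/2$, and apply Lem. 4 to the resulting inequalities. We obtain $s$, $y$, $a$ and the sets $X_j$, and we extend $y$ by $1/2$ on $G_5$ and $G_6$. By (1),
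$$Q=n^{0.7975+o(1)},\qquad f=n^{0.1+o(1)} .$$

*Step 2: Random walks.* Choose vertices $u_1,\dots,u_f$ independently and uniformly. For each pair $\pi=\{i,i'\}\subseteq[f]$ and each $c\in[4]$, choose a uniformly random walk of length $h$ between $u_i$ and $u_{i'}$ in $G_c$. Let $J^c_\pi$ be the set of edges that this walk uses an odd number of times.

Any particular walk is chosen with probability at most $2/(nd^h)$, which is twice its probability under the uniform distribution on all walks. A given edge therefore lies in $J^c_\pi$ with probability at most $\eta=4h/(dn)$. Sets belonging to pairwise disjoint pairs are independent. With positive probability, all of the following hold:

- **(a)** The vertices $u_i$ are distinct.
- **(b)** For every $c$, the sets $J^c_\pi$ and $J^c_{\pi'}$ are disjoint whenever $\pi$ and $\pi'$ are.
- **(c)** For no live line $j$ and no $c$ are there $t$ pairwise disjoint pairs $\pi$ such that each $J^c_\pi$ meets $X_j$.

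Indeed, the failure probabilities are at most $f^2/n$, $4f^4h\eta$ and $4S(f^2Q\eta)^t$. All three tend to zero, since $f^2Q\eta=n^{-0.0025+o(1)}$. We fix such a choice.

*Step 3: Balancing.* The *signature* of a pair $\pi$ is the vector of the four sums $\sum_{e\in J^c_\pi}a_e$. There are at most $q$ signatures. The pairs with the most frequent signature form a graph $\Gamma$ on $[f]$ of average degree at least $f/(2q)$.

Let $Y$ be the common neighbourhood of two independent uniform vertices of $\Gamma$. By convexity, its expected size is at least $f/(4q^2)=6T^2$. A pair with fewer than $3T$ common neighbours lies in $Y$ with probability at most $(3T/f)^2$. So $Y$ contains at most $9T^2/2$ such pairs in expectation. Deleting one vertex from each, we find $T$ vertices of $\Gamma$, any two of which have at least $3T$ common neighbours.

Name these vertices $i(v)$, for the vertices $v$ of $H$. For each of the $3T/2$ edges $g=vv'$ of $H$, greedily pick an unused common neighbour $i(g)$ of $i(v)$ and $i(v')$. Define
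$$J=J^{c(g)}_{\{i(v),i(g)\}},\qquad J'=J^{c(g)}_{\{i(v'),i(g)\}},\qquad A_g=J\setminus J',\qquad B_g=J'\setminus J .$$
Equality of the signatures gives
$$\textstyle\sum_{e\in A_g}a_e=\sum_{e\in B_g}a_e . \tag{3}$$
The set $A_g\cup B_g$ has odd degree exactly at $u_{i(v)}$ and $u_{i(v')}$. These sets are pairwise disjoint: edges of different classes use different expanders, and edges of the same class are covered by (b). Together they contain at most $3Th$ edges.

*Step 4: A base assignment.* Fix a vertex $v_0$ of $H$. Let $\chi'$ be $\chi$ with the charge of $u_{i(v_0)}$ flipped, so that $\chi'$ has even sum. Choose 0/1 values on $G_1,\dots,G_4$ independently with means $y$. Complete them uniformly at random to a solution $x^*$ of the parity constraints for $\chi'$.

Since $G_6$ is connected, all assignments to $G_5$ have the same positive number of completions. The values on $G_5$ are thus independent and uniform, and by symmetry so are those on $G_6$. Apply Hoeffding's inequality to each of the three groups of edges. As $6Se^{-2t}<1$, we can fix $x^*$ so that the left side of every line differs between $x^*$ and $y$ by at most $3k\sqrt{Mt}$.

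*Step 5: The projection.* Starting from $x^*$, set all edges of the sets $A_g$ to $0$ and all edges of the sets $B_g$ to $1$. For each edge whose value changes, also flip a path of length at most $h$ in $G_5$ between its endpoints. The result $x^0$ is again a solution for $\chi'$. Define
$$\rho(x_e)=\begin{cases}z_g&\text{if } e\in A_g,\\ 1-z_g&\text{if } e\in B_g,\\ x^0_e&\text{otherwise.}\end{cases}$$
Give $v_0$ the charge $1$ and all other vertices of $H$ the charge $0$. Under $\rho$, the constraint of $\mathrm{Ts}(G)$ at $u_{i(v)}$ becomes the constraint of $\mathrm{Ts}(H)$ at $v$. All other constraints become identically true.

To see that $\rho$ is a projection, take a clause $C$ of $\mathrm{Ts}(G)$. If no 0/1 point violates $C|\rho$, then it holds on the cube. Otherwise, some 0/1 point $z$ falsifies all its literals. In this case $C$ belongs to a vertex $u_{i(v)}$, and $z$ violates the constraint at $v$. All three variables at $v$ occur in $C|\rho$. So $C|\rho$ is a clause of $\mathrm{Ts}(H)$ with further non-negative terms on its left side, and it holds on $P(\mathrm{Ts}(H))$.

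*Step 6: The projected lines.* Every point in the image of $\rho$ differs from $x^*$ in at most $3Th(h+1)$ coordinates. At such a point, the left side of every line differs from its value at $y$ by less than $\Lambda$. Hence dead lines become true on the whole cube, and line $s$ becomes false on the whole cube.

In a live line $j$, the variable $z_g$ has coefficient zero by (3), unless $A_g\cup B_g$ meets $X_j$. If $4t$ variables had non-zero coefficients, then $t$ of them would belong to one class. These would supply $t$ disjoint pairs contradicting (c).

Lem. 2 now yields a cut refutation of $\mathrm{Ts}(H)$ of width less than $4t$, which contradicts Lem. 6. □

## C Proofs for the Coefficient Hierarchy

### C.1 Proof of Lemma 8: The Width of $\Psi$

A *position* assigns 0/1 values to all colour variables, and to the pointer variables of some nodes, which we call *fixed*. All other pointer variables have the value $1/2$. The *source path* consists of $o$ and the nodes reached from it through the pointers of fixed nodes. A position is *legal* if

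1. it satisfies the clauses $\neg g_{o,c}$ and all clauses that contain pointer variables of fixed nodes, and
2. every node off the source path has a colour.

Legal positions lie in $P(\Psi)$, because every remaining clause has at least two literals of value $1/2$. A legal position exists: fix no node, and give all colours to every node except $o$.

Take a cut derivation of width less than $n$. It suffices to show that no legal position violates any of its lines. Suppose otherwise, let $\ell$ be the first violated line, and take a legal position that violates it. Let $A$ be the set of nodes with a variable in $\ell$. Let $B$ consist of $A$ and, if $\ell$ is justified by SEM, the nodes with a variable in its premises. Then $|A|<n$ and $|B|<3n$. We modify the position in two stages.

*Releasing nodes.* Some colour $c$ occurs in no variable of $\ell$. Release all fixed nodes outside $A$, and then add the colour $c$ to every node off the new source path. If a fixed node points to a node off this path, it is itself off the path. The new position is therefore legal, and the value of $\ell$ has not changed.

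*Fixing nodes.* Treat the unfixed nodes $u\in B$ one at a time. Fewer than $3n$ nodes are fixed at any moment.

- If $u$ is a sink, the source path is too short to reach it. So $u$ has a colour, and we choose a pointer value that $\gamma$ maps to this colour.
- Otherwise, choose a node $v$ in the next layer that is outside $A$, is not fixed, and is not pointed to by a fixed node. This excludes fewer than $7n\le2^w$ nodes. Give $v$ exactly the colours of $u$, and choose the pointer value that leads to $v$.

Two complementary assignments have the chosen value, and their average is $1/2$ in every coordinate. One of them does not increase the left side of $\ell$, and we fix $u$ with it. Recolouring $v$ affects neither $\ell$ nor condition 1 for previously fixed nodes. Moreover, $v$ is off the source path only if $u$ is. The position thus remains legal.

The final position violates $\ell$ and is integral on all variables of the nodes in $B$. Being legal, it lies in $P(\Psi)$ and satisfies all earlier lines. This contradicts either justification of $\ell$. □

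### C.2 Proof of Lemma 9: The Degree of $F$

Independently for each triple, order its variables at random. Set the first to $1$, set the second to $0$, and replace the third by the corresponding variable of $\Psi$. Every clause of $F$ becomes true or becomes a clause of $\Psi$, so this is a projection.

Write a line as $\sum_i|a_i|\,\xi_i\ge D$ with $D\le n-m$. Each literal is set to true with probability $1/3$, and survives with probability $1/3$. We distinguish two cases.

- *The line has at least $3n-3m/2$ literals.* Select exactly that many. The number of them set to true has mean $n-m/2$. It is a sum of at most $3n$ independent contributions in $[0,2]$, one for each triple. It is therefore below $n-m$ with probability at most $\exp(-m^2/(24n))=e^{-t}$. Otherwise, the projected line holds on the whole cube.

- *The line has fewer literals.* The number of survivors has mean below $n-m/2$, and it is a sum of at most $3n$ independent contributions in $[0,1]$. It reaches $n$ with probability at most $\exp(-m^2/(6n))\le e^{-t}$.

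If the refutation has fewer than $e^t$ lines, then under some projection every line holds on the cube or has width less than $n$. By Lem. 2, this contradicts Lem. 8. □

### C.3 Proof of Theorem 10: The Lower Bound

Suppose that $\Phi_{k,t}$ has a cut refutation of weight at most $k$ and length $S<e^t$.

*Localisation.* Let $M=rN$ and $\Lambda=2k\sqrt{Mt}$. Set the selectors to $0$ and apply Lem. 4, obtaining $s$, $y$, $a$ and the sets $X_j$. By (1) and the choice of $r$,
$$2Q/r\le98\,(k^{18}N^3t/r)^{1/4}<e^{-2}.$$
Round the coordinates of $y$ independently, preserving their means. Since $2Se^{-2t}<1$, some resulting 0/1 point $x^*$ satisfies $|a_j\cdot(x^*-y)|\le k\sqrt{Mt}$ for all $j$.

*Cancelling $a$.* Take a maximal family of disjoint pairs of coordinates such that the two members of a pair lie in different copies and have the same entry in $a$. For each of the $2k+1$ possible entries, the unpaired coordinates lie in a single copy. Call a copy *spoilt* for a live line $j$ if one of its coordinates belongs to $X_j$ or is paired with a member of $X_j$. At most $2Q$ copies are spoilt for $j$.

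Choose $t$ copies independently and uniformly. Since
$$t(2k+1)/r+t^2(N+1)/r+S(2Q/r)^t<1,$$
we can fix a choice with the following properties:

- All coordinates of the chosen copies are paired.
- The chosen copies are distinct, and no pair joins two of them.
- For every live line, some chosen copy is not spoilt.

Keep the variables $x_i$ of the chosen copies, replace the partner of each $x_i$ by $1-x_i$, and set all remaining copy variables according to $x^*$. Every live line now omits some chosen copy entirely.

In any mode, the left side of a substituted line $j$ differs from $a_j\cdot y$ by at most
$$k\sqrt{Mt}+2ktN+k(m+1)<\Lambda .$$
So in every mode the dead lines hold on the whole cube, and line $s$ is false on the whole cube.

*Choosing a mode.* From now on we consider only the modes of chosen copies. The degrees of a substituted line in two modes differ by at most $K=2k(m+1)$. Since $m\ge2k$, we have $K\le n-m$.

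Let $j$ be the first index below $s$ whose line has degree greater than $K$ in some mode, or $j=s$ if there is none.

- If $j<s$, the line is live, so it omits a chosen copy $l$. Its degree in mode $l$ is still positive. Select this mode, and fix the other chosen copies to 0/1 values that minimise its left side.
- If $j=s$, select any mode $l$ and any 0/1 values for the other chosen copies.

In both cases, the combined substitution is a projection from $\Phi_{k,t}$ to $F^l$ that makes line $j$ false on the whole cube. Fixing variables cannot increase the degree, so all earlier lines have degree at most $K$. Lem. 2 gives a cut refutation of $F^l$ of degree at most $n-m$ and length below $e^t$. This contradicts Lem. 9. □

### C.4 Proof of Theorem 10: The Upper Bound

The clauses of $\Psi$ have at most $w+3$ literals and $2^w=O(n)$. Hence $F$ and $\Phi_{k,t}$ have polynomial size. It suffices to derive $\neg\sigma_l\ge1$ for each $l$, since adding these lines to the clause $\sigma_1\vee\dots\vee\sigma_r$ gives $0\ge1$.

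Fix $l$, and identify clauses with the sums of their literals. Let $X(u,c)$ be the sum of the triple of $g_{u,c}$. For a set $U$ of pairs $(u,c)$ with distinct colours, put
$$H_U=\sum_{c\in[n]}\tau_{l,c}+\sum_{(u,c)\in U}\big(X(u,c)-1\big).$$
The line $H_U\ge0$ is a sum of tag clauses and bounds. For a clause $C$ over the variables of $F^l$, let $\langle U,C\rangle$ denote the line
$$H_U+\neg\sigma_l+C\ge1 .$$
In it, selectors have coefficients of absolute value at most $k+1$, and all other coefficients lie between $-1$ and $2$. Its weight is thus at most $k+1$. We use two kinds of steps.

*Resolution.* For $C\in F^l$, adding $H_U\ge0$ to the clause $\neg\sigma_l\vee C$ gives $\langle U,C\rangle$. Adding bounds weakens $C$. The sum of $\langle U,C\vee x\rangle$ and $\langle U,C\vee\neg x\rangle$ is
$$2(H_U+\neg\sigma_l+C)\ge1,$$
and division by $2$ gives $\langle U,C\rangle$. For fixed $U$, we can therefore carry out resolution on the second component with weight at most $2k+2$.

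*Unfolding and folding.* Let $U'=U\cup\{(u,c)\}$, where $c$ does not occur in $U$. Suppose that the triple $x_1,x_2,x_3$ of $g_{u,c}$ does not occur in $C$. Write $\langle U,C\vee\mathrm{Maj}(u,c)\rangle$ for the three lines $\langle U,C\vee x_i\vee x_{i'}\rangle$ with $i<i'$. As inequalities,
$$\langle U,\,C\vee x_1\vee x_2\rangle=\langle U',\,C\vee\neg x_3\rangle ,$$
and symmetrically for the other two. So the three lines follow from $\langle U',C\rangle$ by weakening, which we call *unfolding*. Conversely, resolving them with $x_1\vee x_2\vee x_3$ yields $\langle U',C\rangle$, which we call *folding*.

Let $U_u=\{u\}\times[n]$. We derive $\langle U_u,\emptyset\rangle$ for all nodes $u$, working from the sinks towards the source. Consider an assignment to the $3(w+1)$ variables that encode the pointer of $u$, and let $D$ be the clause that excludes it.

- *The node $u$ is a sink, and the assignment selects colour $c$.* The clauses of $F^l$ give $\langle U_u\setminus\{(u,c)\},D\vee\mathrm{Maj}(u,c)\rangle$ by resolution on one triple. Folding gives $\langle U_u,D\rangle$.

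- *The assignment points to a node $v$.* Weaken $\langle U_v,\emptyset\rangle$ to $\langle U_v,D\rangle$. For each colour $c$ in turn, unfold $(v,c)$, pass from $D\vee\mathrm{Maj}(v,c)$ to $D\vee\mathrm{Maj}(u,c)$, and fold $(u,c)$. The middle step is resolution on six variables with the clauses that express inheritance. We again arrive at $\langle U_u,D\rangle$.

Resolving the $2^{3(w+1)}=O(n^3)$ lines $\langle U_u,D\rangle$ gives $\langle U_u,\emptyset\rangle$.

At the source, unfold the colours one at a time, and eliminate each $\mathrm{Maj}(o,c)$ with the clauses that come from $\neg g_{o,c}$. What remains is
$$\textstyle\sum_c\tau_{l,c}+\neg\sigma_l\ge1 .$$
We remove the occurrences of tag literals one by one. Suppose that the current line is $H+\xi+\neg\sigma_l\ge1$, where $\xi$ is one occurrence and $H$ is the sum of the others. The formula contains the clause $\neg\sigma_l\vee\neg\xi$, and adding bounds to it gives $H+\neg\xi+\neg\sigma_l\ge1$. Adding the two lines and dividing by $2$ gives $H+\neg\sigma_l\ge1$. Eventually we reach $\neg\sigma_l\ge1$.

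The derivation has polynomial length. All its sums can be formed two lines at a time, and no line has weight above $2k+2$. □
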